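# Conjugacy rigidity of closed surfaces without conjugate points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed Riemannian surface without conjugate points is determined up to isometry, among all closed Riemannian surfaces, by the smooth conjugacy class of its geodesic flow. In negative Euler characteristic, the smooth orbit foliation alone determines the metric up to scale. We assume neither hyperbolicity nor a sign condition on the curvature. The proof adapts the Paternain–Salo–Uhlmann extension of holomorphic 1-forms to invariant distributions. Their construction needs the Anosov property, and we replace it by a small twist of the Pestov identity.

## 1. Introduction

Surfaces are closed and connected. Metrics and maps are $C^\infty$ unless stated otherwise. We write $p:SM\to M$ for the unit tangent bundle, $\varphi_t$ for the geodesic flow and $X$ for its generator.

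An *orbit equivalence* is a diffeomorphism $\Phi:SM_1\to SM_2$ such that
$$d\Phi(X_1)=\lambda\,(X_2\circ\Phi)$$
for a positive function $\lambda$ on $SM_1$. It is a *conjugacy* if $\lambda\equiv1$. A surface is *conjugacy rigid* if every surface whose geodesic flow is conjugate to its own is isometric to it.

The conjugacy rigidity problem asks which manifolds have this property; see [CK, C2, BM]. Some hypothesis is needed, since every closed surface carries non-isometric metrics with conjugate flows [CK]. Those examples are built from Zoll spheres and have conjugate points.

### Previous results

For surfaces without conjugate points, the best previous results known to me are these.

* **Nonpositive curvature.** Otal [O] treated two negatively curved metrics. Croke [C1] and Croke–Fathi–Feldman [CFF] proved rigidity when one of the two surfaces is nonpositively curved. Flat surfaces are also covered by Croke–Kleiner [CK].
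* **Anosov flows.** Guillarmou–Lefeuvre–Paternain [GLP] proved rigidity for Anosov surfaces and classified their conjugacies.

In these classes, in genus at least two, one even has marked length spectrum rigidity. Neither class contains all surfaces without focal points. A general surface without conjugate points can be much wilder: for example, its Green bundles can be discontinuous [BBB].

### New results

**Theorem A.** *Let $(M_1,g_1)$ be a surface without conjugate points with $\chi(M_1)<0$, and let $(M_2,g_2)$ be any surface. Let $\Phi:SM_1\to SM_2$ be an orbit equivalence, and let $c$ be the Liouville mean of $\lambda$. Then there are a diffeomorphism $F:M_1\to M_2$ and a function $s\in C^\infty(SM_1)$ such that*
$$F^*g_2=c^2g_1,\qquad \Phi(v)=\varphi^2_{s(v)}\big(c^{-1}dF(v)\big).$$
*If $\Phi$ is a conjugacy, then $F$ is an isometry and $s$ is constant.*

**Corollary B.** *Every closed surface without conjugate points is $C^\infty$ conjugacy rigid.*

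Indeed, such a surface has $\chi\le0$. If $\chi=0$ it is flat [H], so it has a nonzero parallel vector field and is conjugacy rigid by [CK]. If $\chi<0$, Theorem A applies.

Theorem A fails for $\chi=0$, since all flat tori are orbit equivalent. It also fails for merely continuous orbit equivalences, by structural stability. We do not claim marked length spectrum rigidity: outside the classes above, equal marked length spectra are not known to give a smooth conjugacy.

### The method

Paternain, Salo and Uhlmann [PSU2] used the Pestov identity and duality to extend any holomorphic 1-form on an Anosov surface to a flow-invariant distribution with only positive Fourier modes in the fibres. In [GLP] these distributions are transported by the conjugacy, and a wavefront set argument recovers the period matrix. Torelli's theorem, finite covers and an argument of Katok [K] then give the isometry. We follow that outline.

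Without the Anosov property the coercive estimate of [PSU2] is unavailable, and we do not know whether these invariant distributions exist. The new step is to work with almost invariant ones.

We twist the Pestov identity by a connection of small constant curvature, proportional to $\tau$. (Auxiliary connections of *large* curvature were used on simple surfaces in [PSU1].) This produces distributions of size $O(\tau^{-1/2})$ that are invariant up to an error $O(\tau^{1/2})$. They need not converge as $\tau\to0$. However, the twisted estimate on the second surface, with the different parameter $\tau^{2/3}$, shows that after transport by $\Phi$ their negative Fourier modes tend to zero. This is enough to recover the periods.

Until §5.4, both surfaces are oriented and have genus at least two.

## 2. A twisted Pestov identity

In this section $(M,g)$ has no conjugate points. We use the conventions of [PSU2, §2]. The vector field $V$ generates rotation of the fibres, and
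$$[X,V]=X_\perp,\qquad [V,X_\perp]=X,\qquad [X,X_\perp]=-KV,$$
where $K$ is the curvature. These three fields preserve the Liouville measure $\mu$. Unlabelled norms and inner products are those of $L^2(SM,\mu)$.

Functions and distributions on $SM$ have Fourier expansions $u=\sum u_k$ with $Vu_k=iku_k$. Let $\Omega_k$ be the space of smooth functions of mode $k$. We have $X=\eta_++\eta_-$, where $\eta_\pm=\frac12(X\pm iX_\perp)$ maps $\Omega_k$ to $\Omega_{k\pm1}$.

We regard 1-forms on $M$ as functions in $\Omega_{-1}\oplus\Omega_1$. The holomorphic 1-forms are then the $a\in\Omega_1$ with $\eta_-a=0$. Put
$$C_+^\infty=\{u\in C^\infty(SM):u_k=0\text{ for }k\le0\},\qquad \Lambda u=\sum_{k\ge2}k\,u_k .$$

By Hopf [H], there is a bounded measurable real function $r$ on $SM$, smooth along orbits, with
$$Xr+r^2+K=0. \tag{1}$$

Let $\kappa=-2\pi\chi(M)/\operatorname{Area}(M)>0$. By Gauss–Bonnet there is a real $q\in C^\infty(M)$ with
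$$K+\Delta q=-\kappa,\qquad\text{where }\Delta q=(X^2+X_\perp^2)q .$$
Put $A=X_\perp q$. For real $\tau$ define the formally skew-adjoint operators
$$X_\tau=X+i\tau A,\qquad V_\tau=V-i\tau,\qquad Y_\tau=X_\perp-i\tau\,(Xq).$$

**Proposition 1.** *There is a constant $C$ such that, for all $u\in C_+^\infty$ and $0<\tau\le\frac12$,*
$$\tfrac12\kappa\tau\|u\|^2\le\|\Lambda X_\tau u\|^2, \tag{2}$$
$$\|u\|^2\le C\big(\tau^{-1}\|\Lambda Xu\|^2+\tau\|Vu\|^2\big). \tag{3}$$

*Proof.* The structure equations give $VA=Xq$ and $VXq=-A$. Hence
$$[X_\tau,V_\tau]=Y_\tau,\qquad [V_\tau,Y_\tau]=X_\tau,$$
$$[X_\tau,Y_\tau]=-KV-i\tau\Delta q=-KV_\tau+i\tau\kappa .$$
Let $P=V_\tau X_\tau$, so that $P^*=X_\tau V_\tau=P+Y_\tau$. Then
$$
\begin{aligned}
P^*P-PP^*&=Y_\tau V_\tau X_\tau-V_\tau X_\tau Y_\tau\\
&=-X_\tau^2-V_\tau[X_\tau,Y_\tau]\\
&=-X_\tau^2+V_\tau KV_\tau-i\tau\kappa V_\tau .
\end{aligned}
$$
Apply this to $u$ and pair with $u$. With $\psi=V_\tau u$, we get
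$$\|V_\tau X_\tau u\|^2-\|X_\tau u\|^2=\|X_\tau\psi\|^2-\langle K\psi,\psi\rangle+\tau\kappa\sum_k(k-\tau)\|u_k\|^2. \tag{4}$$

Since $A$ is real, $X|\psi|^2=2\operatorname{Re}(\bar\psi X_\tau\psi)$. So (1) gives
$$|X_\tau\psi-r\psi|^2=|X_\tau\psi|^2-K|\psi|^2-X(r|\psi|^2).$$
Integration yields $\|X_\tau\psi\|^2-\langle K\psi,\psi\rangle\ge0$. The right side of (4) is therefore at least $\frac12\kappa\tau\|u\|^2$.

The function $X_\tau u$ has only modes $k\ge0$, so the left side of (4) equals
$$\sum_{k\ge0}\big((k-\tau)^2-1\big)\|(X_\tau u)_k\|^2 .$$
The coefficient is negative for $k=0,1$ and at most $k^2$ for $k\ge2$. This proves (2).

Finally, $\|\Lambda(Au)\|\le\|V(Au)\|\le C\|Vu\|$, because $\|u\|\le\|Vu\|$ on $C_+^\infty$. Thus $\|\Lambda X_\tau u\|\le\|\Lambda Xu\|+C\tau\|Vu\|$, and (3) follows from (2). ∎

**Corollary 2.** *Every $u\in C^\infty(SM)$ with $Xu=0$ is constant.*

This also follows from the known transitivity of the flow, but (3) gives it directly.

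*Proof.* Let $u^+=\sum_{k\ge1}u_k$. Then $\Lambda Xu^+=\Lambda Xu=0$. Letting $\tau\to0$ in (3) gives $u^+=0$. The same applies to $\bar u$. So $u$ is a function on $M$, and $du=0$. ∎

**Proposition 3.** *Let $a$ be a holomorphic 1-form. For $0<\tau\le\frac12$ there is $w_\tau\in H^{-1}(SM)$, with only modes $k\ge1$, such that*
$$Xw_\tau=-i\tau Aw_\tau,\qquad (w_\tau)_1=e^{\tau q}a,\qquad \|w_\tau\|_{H^{-1}}\le C\tau^{-1/2},$$
*where $C$ is independent of $\tau$.*

*Proof.* Since $iA=\eta_+q-\eta_-q$, the part of $X_\tau$ that lowers the mode is $\eta_--\tau(\eta_-q)$. It annihilates $e^{\tau q}a$. Hence $e_\tau:=X_\tau(e^{\tau q}a)$ lies in $\Omega_2$, and $\|e_\tau\|\le C$.

By (2), the functional
$$\Lambda X_\tau u\longmapsto\langle u,e_\tau\rangle,\qquad u\in C_+^\infty,$$
is well defined on a subspace of $L^2$ and has norm at most $C\tau^{-1/2}$. So there is $h_\tau\in L^2$ with $\|h_\tau\|\le C\tau^{-1/2}$ and
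$$\langle\Lambda X_\tau u,h_\tau\rangle=\langle u,e_\tau\rangle\qquad\text{for all }u\in C_+^\infty .$$
Both sides vanish if $u$ has only modes $k\le0$. The identity therefore holds for all smooth $u$, and it says that $X_\tau\Lambda h_\tau=-e_\tau$. Take $w_\tau=e^{\tau q}a+\Lambda h_\tau$. ∎

## 3. What an orbit equivalence preserves

Let $\Phi$ be as in Theorem A.

### 3.1. The transverse area form

Let $\alpha$ be the contact form, so $\alpha(X)=1$ and $\alpha(X_\perp)=\alpha(V)=0$. Then $\iota_Xd\alpha=0$ and $d\alpha(X_\perp,V)=1$. We orient $SM$ by $\alpha\wedge d\alpha$, which is the Liouville volume form.

For any 1-form $\omega$ on $SM$ we have $\omega\wedge d\alpha=\omega(X)\,\alpha\wedge d\alpha$. By Stokes' theorem,
$$\int_{SM}\omega(X)\,d\mu=0\qquad\text{if }d\omega=0. \tag{5}$$

The closed form $\Phi^*d\alpha_2$ has $X_1$ in its kernel. It is therefore flow invariant and equals $c'\,d\alpha_1$ for a function $c'$ with $X_1c'=0$. By Corollary 2, $c'$ is constant. Applying (5) to $\Phi^*\alpha_2-c'\alpha_1$ gives $c'=c$.

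Replace $g_2$ by $c^{-2}g_2$, identifying the unit tangent bundles by scaling. From now on, then,
$$c=1,\qquad \Phi^*d\alpha_2=d\alpha_1,\qquad \Phi^*(\alpha_2\wedge d\alpha_2)=\lambda\,\alpha_1\wedge d\alpha_1 . \tag{6}$$
In particular $\Phi$ preserves orientation, and $M_1$ and $M_2$ have the same area.

### 3.2. Absence of conjugate points

Let $\Sigma=\{\xi\in T^*SM:\xi(X)=0\}$. For $\xi\in\Sigma_v$ put
$$\xi_t=\xi\circ d\varphi_{-t}\in\Sigma_{\varphi_tv},\qquad j_\xi(t)=\xi_t(V).$$
For any vector field $Z$ we have $\frac{d}{dt}\xi_t(Z)=\xi_t([X,Z])$. Hence
$$j_\xi'=\xi_t(X_\perp),\qquad j_\xi''+Kj_\xi=0 .$$
This identifies $\Sigma_v$ with the space of solutions of the scalar Jacobi equation along the geodesic of $v$.

Trivialize $\Sigma$ by $z(\xi)=\xi(X_\perp)+i\xi(V)\in\mathbb C=\mathbb R^2$. For $\xi,\xi'\in\Sigma_v$ we have $\xi\wedge\xi'=\det(z(\xi),z(\xi'))\,d\alpha$. By (6), the map $\Phi_*\xi=\xi\circ d\Phi^{-1}$ from $\Sigma_1$ to $\Sigma_2$ is therefore given by a smooth matrix function
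$$B:SM_1\to SL(2,\mathbb R).$$

Let $\Theta(t,v)=\int_0^t\lambda(\varphi^1_{t'}v)\,dt'$, so that $\Phi(\varphi^1_tv)=\varphi^2_{\Theta(t,v)}(\Phi v)$. Differentiate this in $v$. The term involving $d\Theta$ is a multiple of $X_2$, which $\Sigma_2$ annihilates. Thus
$$\Phi_*(\xi_t)=(\Phi_*\xi)_{\Theta(t,v)} . \tag{7}$$

**Lemma 4.** *The metric $g_2$ has no conjugate points.*

For conjugacies, compare [C1].

*Proof.* Let $j$ be a nonzero Jacobi solution for either metric, and let $\vartheta$ be a continuous argument of $j'+ij$. Then $j=0$ exactly when $\vartheta\in\pi\mathbb Z$, and $\vartheta'=1$ at such times. So on a compact interval containing $n$ zeros of $j$, the increment of $\vartheta$ differs from $\pi n$ by at most $\pi$. For $g_1$ the increment is at most $2\pi$.

Write $B=RS$, with $R$ a rotation and $S$ positive definite symmetric. Let $\omega$ be the differential of the circle-valued angle of $R$. It is a closed 1-form on $SM_1$. The matrix $S$ changes arguments by less than $\pi/2$. By (7), the number $n$ of zeros of any nonzero $g_2$-Jacobi solution along $\Phi(\varphi^1_{[0,T]}v)$ therefore satisfies
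$$n\le4+\frac1\pi\int_0^T\omega(X_1)(\varphi_t^1v)\,dt . \tag{8}$$

Suppose $g_2$ has conjugate points. Zeros of nonzero Jacobi solutions are simple. So there are $L>0$ and a nonempty open set $U\subset SM_1$ such that $\Phi(\varphi^1_{[0,L]}v)$ contains a pair of conjugate points for every $v\in U$. By Sturm separation, every Jacobi solution vanishes somewhere on each such segment.

Now let $v$ be arbitrary, and fix a nonzero solution along the image of its orbit. Each $t\in[0,T]$ with $\varphi^1_tv\in U$ is followed within $g_1$-time $L$ by a zero. Hence (8) gives
$$\int_0^T1_U(\varphi^1_tv)\,dt\le L\Big(4+\frac1\pi\int_0^{T+L}\omega(X_1)(\varphi^1_tv)\,dt\Big).$$
Integrating in $v$ and using (5), we get $T\mu(U)\le4L\,\mu(SM_1)$ for every $T$. This is a contradiction. ∎

### 3.3. The cone of positive Jacobi solutions

For a surface without conjugate points, define
$$\mathcal C=\{\xi\in\Sigma: j_\xi(t)>0\text{ for all }t\in\mathbb R\}.$$
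A nonnegative Jacobi solution is either positive or identically zero. So $\mathcal C$ is closed in $T^*SM\setminus0$. Each fibre $\mathcal C_v$ is convex. It is nonempty because, by (1),
$$y(t)=\exp\int_0^tr(\varphi_{t'}v)\,dt'$$
is a positive solution. The fibre may be a single ray, and it need not depend continuously on $v$.

**Lemma 5.** *After possibly reversing the orientation of $M_2$, we have $\Phi_*\mathcal C_1=\mathcal C_2$.*

*Proof.* First consider either surface, and fix $v$ and $y$ as above. The function $\nu(t)=\int_0^ty^{-2}$ is an increasing bijection from $\mathbb R$ onto an interval $(\nu_-,\nu_+)$. The Jacobi solutions are the functions $y\,(c_0+c_1\nu)$.

The line $\ell(t)\subset\Sigma_v$ of solutions vanishing at time $t$ is spanned by $y\,(\nu-\nu(t))$. The $z$-coordinate of this solution is
$$1-y'(0)\nu(t)-i\nu(t).$$
So $\ell(t)$ moves injectively and clockwise in the circle $\mathbb P(\Sigma_v)$. Its limit $\ell^\pm$ as $t\to\pm\infty$ is spanned by $y\,(\nu-\nu_\pm)$ if $\nu_\pm$ is finite, and by $y$ otherwise.

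Thus the lines of solutions having a zero form the open clockwise arc from $\ell^-$ to $\ell^+$. If $\ell^-=\ell^+$, this arc is the circle minus that point. The complement of the arc is the projectivization of $\mathcal C_v$.

We now characterize $\ell^\pm$ without reference to $V$. For a nonzero solution $j=y\,(c_0+c_1\nu)$, consider the tail integral
$$\int^{+\infty}\frac{dt}{j^2}=\int^{\nu_+}\frac{d\nu}{(c_0+c_1\nu)^2}.$$
It diverges exactly when $j\in\ell^+$. The analogous statement holds at $-\infty$.

Choose $k>0$ with $K\ge-k^2$. If $j$ has no zero in $[t-1,t+1]$, Riccati comparison gives $|j'(t)/j(t)|\le k\coth k$. Since $j_\xi$ has at most one zero, $|j_\xi(t)|$ and $|z(\xi_t)|$ are comparable for large $|t|$. So for $\xi\neq0$,
$$\xi\in\ell^\pm\iff\int_0^\infty|z(\xi_{\pm t})|^{-2}\,dt=\infty .$$

By (7) and the boundedness of $B^{\pm1}$ and $\lambda^{\pm1}$, this condition is preserved by $\Phi_*$. Hence $\Phi_*\ell_1^\pm=\ell_2^\pm$. Since $\det B=1$, the clockwise arcs correspond, and so do their complements. The fibres of the cones are connected, so
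$$\Phi_*\mathcal C_{1,v}=\varepsilon(v)\,\mathcal C_{2,\Phi v},\qquad\varepsilon(v)=\pm1 .$$

The unit covectors in each $\mathcal C_i$ form a compact set. It follows that both $\{\varepsilon=1\}$ and $\{\varepsilon=-1\}$ are closed, so $\varepsilon$ is constant. Reversing the orientation of $M_2$ changes the signs of $V$ and $\mathcal C_2$, and leaves $\alpha_2$ unchanged. ∎

We fix this orientation of $M_2$.

## 4. The Hodge structure is preserved

The centre of $\pi_1(SM_i)$ is generated by the fibre, and the quotient by it is $\pi_1(M_i)$. So $\Phi$ induces an isomorphism $\pi_1(M_1)\to\pi_1(M_2)$. By the Dehn–Nielsen–Baer theorem [FM] and asphericity of $M_2$, there is a diffeomorphism $f:M_1\to M_2$ with a homotopy
$$p_2\circ\Phi\simeq f\circ p_1. \tag{9}$$

**Proposition 6.** *The map $f$ preserves orientation, and $f^*H^{1,0}(M_2)=H^{1,0}(M_1)$.*

### 4.1. Wavefront sets of families

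Let $(W_\tau)$ be a bounded family in $H^{-1}(SM)$. We define its wavefront set by the usual condition, with estimates uniform in $\tau$. That is, a nonzero covector $\xi$ at $v$ lies outside $\mathrm{WF}(W_\tau)$ if, in a chart, there are a cutoff $\chi$ with $\chi(v)\ne0$ and a conic neighbourhood of $\xi$ on which
$$\sup_\tau|\widehat{\chi W_\tau}(\zeta)|\le C_N(1+|\zeta|)^{-N}\qquad\text{for all }N .$$
We use three facts.

**(W1)** This set transforms naturally under a fixed diffeomorphism. It is not enlarged by multiplying $W_\tau$ by functions $m_\tau$ that are bounded in $C^\infty$.

**(W2)** If every $W_\tau$ has only modes $k\ge1$, then $\mathrm{WF}(W_\tau)\subset\{\xi(V)\ge0\}$.

**(W3)** If $\mathrm{WF}(W_\tau)\subset\{\xi(V)>0\}$, then the negative parts $(W_\tau)_{<0}=\sum_{k<0}(W_\tau)_k$ are bounded in $C^\infty$.

Fact (W1) is standard: the estimates in [Hö, §§8.1–8.2] are uniform on bounded families. For the other two, use local coordinates $(x,\theta)$ with $V=\partial_\theta$.

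In (W2), after a cutoff in $x$, the Fourier transform is carried by $\mathbb R^2\times\{1,2,\dots\}$ and has a uniform polynomial bound. A further cutoff convolves it with a Schwartz function. The result decays rapidly, uniformly in $\tau$, in each cone $\{\zeta_\theta\le-\epsilon|\zeta|\}$.

In (W3), compactness gives a finite partition of unity $(\chi_l)$ such that each $\widehat{\chi_lW_\tau}$ decays rapidly on the whole half-space $\{\zeta_\theta\le0\}$, uniformly in $\tau$. Restricting to negative integers $\zeta_\theta$ and inverting shows that $(\chi_lW_\tau)_{<0}$ is bounded in $C^\infty$. Now sum over $l$.

### 4.2. The negative modes tend to zero

Fix a holomorphic 1-form $a$ on $M_1$. Let $w_\tau$ be given by Proposition 3, and put $w'_\tau=w_\tau\circ\Phi^{-1}$.

**Lemma 7.** *The negative part of $w'_\tau$ on $SM_2$ is smooth, and $\|(w'_\tau)_{<0}\|=O(\tau^{1/6})$ as $\tau\to0$.*

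*Proof.* The family $\tau^{1/2}w_\tau$ is bounded in $H^{-1}$. Let $\mathcal W$ be its wavefront set. The transport equation gives
$$w_\tau\circ\varphi^1_t=\exp\Big(-i\tau\int_0^tA\circ\varphi^1_{t'}\,dt'\Big)\,w_\tau .$$
For fixed $t$ these multipliers are bounded in $C^\infty$. By (W1), $\mathcal W$ is invariant under the lifted flow.

In a flow box, the same equation expresses $w_\tau$ as such a multiplier times a distribution independent of the flow variable. Hence $\mathcal W\subset\Sigma_1$. By (W2) and invariance, every $\xi\in\mathcal W$ satisfies $j_\xi(t)\ge0$ for all $t$. So $\mathcal W\subset\mathcal C_1$, and Lemma 5 gives
$$\mathrm{WF}(\tau^{1/2}w_\tau')\subset\mathcal C_2\subset\{\xi(V)>0\}.$$

Moreover,
$$X_2w_\tau'=\tau\,m\,w_\tau',\qquad m=(-iA/\lambda)\circ\Phi^{-1}.$$
By (W1) and (W3), both $(w_\tau')_{<0}$ and $(mw_\tau')_{<0}$ are $O(\tau^{-1/2})$ in every $C^N$ norm.

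Let $u=\overline{(w_\tau')_{<0}}\in C_+^\infty(SM_2)$. For $k\ge2$, the mode $-k$ of $X_2w'_\tau$ involves only negative modes of $w'_\tau$. Hence $(X_2u)_k=\tau\,\overline{(mw_\tau')_{-k}}$ for $k\ge2$. It follows that
$$\|\Lambda X_2u\|\le C\tau^{1/2},\qquad \|Vu\|^2\le\|u\|\,\|V^2u\|\le C\tau^{-1/2}\|u\| .$$

By Lemma 4 we may apply (3) on $M_2$, with any parameter $\sigma\in(0,\frac12]$:
$$\|u\|^2\le C\Big(\frac\tau\sigma+\sigma\tau^{-1/2}\|u\|\Big).$$
Absorbing the last term gives $\|u\|^2\le C(\tau/\sigma+\sigma^2/\tau)$. For small $\tau$, take $\sigma=\tau^{2/3}$. Then $\|u\|^2\le C\tau^{1/3}$. ∎

### 4.3. Proof of Proposition 6

Let $b$ be a holomorphic 1-form on $M_2$. By (9),
$$\Phi^*p_2^*b=p_1^*f^*b+dH$$
for some $H\in C^\infty(SM_1)$. Change variables in $\int w_\tau'\,p_2^*b\wedge d\alpha_2$, using (6). This gives the following identity of distributional pairings:
$$\int_{SM_2}w_\tau'\,b\,d\mu_2=\int_{SM_1}w_\tau\,(f^*b)\,d\mu_1+\int_{SM_1}w_\tau\,X_1H\,d\mu_1 .$$
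We examine the three terms.

* Since $b\in\Omega_1$, the left side involves only the mode $-1$ of $w'_\tau$. It tends to zero by Lemma 7.
* The last term equals $i\tau\int w_\tau AH\,d\mu_1$, which is $O(\tau^{1/2})$.
* Since $f^*b\in\Omega_{-1}\oplus\Omega_1$, the first term on the right equals $\int e^{\tau q}a\,(f^*b)\,d\mu_1$.

Letting $\tau\to0$ and integrating over the fibres, we obtain
$$0=\int_{SM_1}a\,(f^*b)\,d\mu_1=\pi i\int_{M_1}a\wedge f^*b .$$
This holds for every holomorphic $a$. The space $H^{1,0}(M_1)$ is its own annihilator for the cup product, so $[f^*b]\in H^{1,0}(M_1)$. The two genera agree, so $f^*H^{1,0}(M_2)=H^{1,0}(M_1)$.

Finally, for $b\neq0$ both $i\int b\wedge\bar b$ and $i\int f^*b\wedge\overline{f^*b}$ are positive. Thus $\deg f=1$. ∎

## 5. Proof of Theorem A

### 5.1. The conformal class

We use the following classical results for closed Riemann surfaces of genus at least two.

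1. **Strong Torelli theorem** [Mi, Theorem 12.1]. An isomorphism of integral first cohomology groups that preserves the cup product and the Hodge decomposition equals $\pm F^*$ for a biholomorphism $F$.
2. The group of conformal automorphisms is finite and acts faithfully on $H^1$ [FM, Chapters 6–7].
3. Two elements of the fundamental group that are conjugate in every finite quotient are conjugate [S].
4. An automorphism of the fundamental group that preserves every conjugacy class is inner [G].

**Lemma 8.** *The map $f$ is homotopic to a biholomorphism $F$.*

*Proof.* Let $N$ be a normal subgroup of finite index in $\pi_1(M_2)$, with quotient $G$. Let $M_2^N\to M_2$ be the associated $G$-cover, and let $M_1^N$ be its pullback by $f$. Then $f$ lifts to a $G$-equivariant diffeomorphism $f^N$.

Lifting the homotopy (9) gives an orbit equivalence $\Phi^N:SM_1^N\to SM_2^N$ with $p_2\Phi^N\simeq f^Np_1$. It still satisfies (6) and preserves the positive cones. So Proposition 6 applies to $f^N$. By Torelli's theorem there is a biholomorphism $F^N:M_1^N\to M_2^N$ with $(F^N)^*=\pm(f^N)^*$.

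For $\gamma\in G$, the automorphisms $F^N\gamma(F^N)^{-1}$ and $\gamma$ of $M_2^N$ act identically on $H^1$, so they are equal. Thus $F^N$ is equivariant and descends to a biholomorphism $F_N:M_1\to M_2$. The pullbacks of $M_2^N$ by $F_N$ and by $f$ are then isomorphic principal $G$-bundles. Hence, for every loop $\delta$ in $M_1$, the loops $F_N\circ\delta$ and $f\circ\delta$ determine the same conjugacy class in $G$.

Take $N=N_n$, the intersection of all subgroups of index at most $n$. There are only finitely many biholomorphisms $M_1\to M_2$, so one of them, $F$, equals $F_{N_n}$ for infinitely many $n$. Then $F\circ\delta$ and $f\circ\delta$ are conjugate in every finite quotient of $\pi_1(M_2)$. By results 3 and 4, $F_*$ and $f_*$ differ by an inner automorphism. So $F\simeq f$. ∎

### 5.2. The conformal factor

Write $F^*g_2=\rho^2g_1$ with $\rho>0$. We use Katok's averaging argument [K].

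Since $p_2\Phi\simeq Fp_1$, the two paths
$$t\mapsto F(p_1\varphi^1_tv),\qquad t\mapsto p_2\Phi(\varphi^1_tv),\qquad 0\le t\le T,$$
are homotopic, with endpoints moving along paths of length at most a constant $C_0$ independent of $v$ and $T$. The second path is a $g_2$-geodesic of length $\Theta(T,v)$. By Lemma 4 it minimizes length in its homotopy class with fixed endpoints. Therefore
$$\int_0^T\rho(p_1\varphi^1_tv)\,dt\ge\int_0^T\lambda(\varphi^1_tv)\,dt-2C_0 .$$
Average over $v$, divide by $T$, and let $T\to\infty$. This shows that the mean of $\rho$ on $(M_1,g_1)$ is at least $1$.

The two areas are equal, so the mean of $\rho^2$ is $1$. The mean of $(\rho-1)^2$ is therefore at most $0$. Hence $\rho\equiv1$, and $F$ is an isometry.

### 5.3. The form of $\Phi$

Call $v\in S\widetilde M_1$ *expansive* if its geodesic is the only one with its ordered pair of endpoints at infinity. Expansive vectors are dense. Indeed, on a surface of genus at least two without conjugate points, the measure of maximal entropy has full support and gives full measure to the projection of the expansive set [CKW, Theorem 1.1 and its proof].

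Let $\Psi=(dF)^{-1}\circ\Phi$. Since $p_1\Psi\simeq p_1$, it has a lift $\widetilde\Psi$ to $S\widetilde M_1$ that commutes with deck transformations and moves footpoints by at most $C_0$. So the geodesics of $v$ and $\widetilde\Psi v$ have the same endpoints.

For expansive $v$, it follows that $\widetilde\Psi v=\varphi^1_{s}v$ for some $s$ with $|s|\le C_0$. By density and compactness of $[-C_0,C_0]$, this holds for every $v$. The number $s$ is given by
$$s(v)=\big\langle\exp_{p_1v}^{-1}(p_1\widetilde\Psi v),\,v\big\rangle ,$$
so it is smooth and invariant under deck transformations. Thus
$$\Phi(v)=\varphi^2_{s(v)}(dF(v)),\qquad \lambda=1+X_1s .$$
If $\Phi$ is a conjugacy, then $X_1s=0$, and $s$ is constant by Corollary 2. Undoing the normalization (6) proves Theorem A for orientable surfaces of genus at least two.

### 5.4. The general case

Now assume only the hypotheses of Theorem A. The group $\pi_1(SM_2)\cong\pi_1(SM_1)$ is not virtually abelian. If $\chi(M_2)\ge0$, then $SM_2$ would be finitely covered by $S^3$ or $T^3$. Hence $\chi(M_2)<0$.

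The fibre subgroup is the largest normal cyclic subgroup of $\pi_1(SM_i)$, and conjugation acts on it by the orientation character. So $M_1$ is orientable if and only if $M_2$ is. If neither is orientable, $\Phi$ lifts to an orbit equivalence $\widehat\Phi$ between the orientation covers. This lift intertwines the differentials of the deck involutions $\iota_1$ and $\iota_2$.

Normalize $c=1$, and let $\widehat F$ and $\widehat s$ be given by the orientable case. The isometries $\widehat F$ and $\iota_2\widehat F\iota_1$ both lie in the homotopy class determined by $\widehat\Phi$. By result 2 they are equal, so $\widehat F$ descends.

The function $X_1\widehat s=\lambda-1$ is invariant under $d\iota_1$. So $\widehat s\circ d\iota_1-\widehat s$ is constant by Corollary 2. It changes sign under $d\iota_1$, so it vanishes. Thus $\widehat s$ also descends, and Theorem A is proved. ∎
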